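\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Cp}{\mathbb C_+}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dett}{\det\nolimits_2}

\title{The nonlinear Fourier transform and modified scattering for KP-II with square integrable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large-time behavior of every real $L^2$ solution of the KP-II equation in the plane. Scattering is known for localized data and is known to fail for some square integrable data. We show that each solution is asymptotic in $L^2$ to a linear wave with an explicit phase correction, which is linear in the initial data and grows at most like $\sqrt{\log|t|}$. The method is to let the complex geometric optics solutions of the heat equation grow slowly at infinity. We prove that there are no exceptional points, and that a renormalized scattering transform is continuous and norm preserving on $L^2$. This gives a necessary and sufficient condition for scattering and identifies all radial weights that guarantee it.
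\end{abstract}

\section{Introduction}

Let $u\in L^2(\R^2)$ be real-valued. This paper concerns the scattering transform of the heat operator with potential $u$. Write $z=(x,y)$, let $k=a+ib$ lie in the upper half-plane $\Cp$, and put $E_k(z)=e^{kx+k^2y}$. The complex geometric optics solutions $\psi=E_k\mu$ are defined by
\begin{equation}
\begin{cases}
(\partial_y-\partial_x^2-u)\psi(\cdot,k)=0\\
\mu(\cdot,k)-1\in L^4(\R^2).
\end{cases}
\label{eq:heat}
\end{equation}
We say that $k$ is exceptional if the heat equation in \eqref{eq:heat} has a solution $\psi\neq0$ with $E_k^{-1}\psi\in L^4$. Set
\[\zeta_k=(-2b,-4ab),\qquad e_k(z)=e^{i\zeta_k\cdot z}=E_{\bar k}(z)/E_k(z).\]
For $u\in C_c^\infty(\R^2)$, the scattering transform is
\begin{equation}
s(k)=\int_{\R^2}\overline{e_k(z)}\,u(z)\mu(z,k)\,dz,
\label{eq:scat}
\end{equation}
and the solutions satisfy the $\bar\partial_k$ equation
\begin{equation}
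\bar\partial_k\mu=\frac{s(k)}{2\pi i}\,e_k\,\overline{\mu}.
\label{eq:dbar}
\end{equation}
The linearization of \eqref{eq:scat} is the Fourier transform $\cF u(k)=\hat u(\zeta_k)$, where $\hat u(\zeta)=\int e^{-i\zeta\cdot z}u\,dz$ and $\zeta=(\xi,\eta)$. It maps the real functions in $L^2(\R^2)$ isometrically onto the space $\cH$ with norm
\[\|s\|_{\cH}^2=\frac4{\pi^2}\int_{\Cp}b\,|s(k)|^2\,dk,\]
where $dk$ denotes area measure.

Our reason for studying this transform is the Kadomtsev--Petviashvili II equation
\begin{equation}
u_t+u_{xxx}+6uu_x+3\partial_x^{-1}u_{yy}=0,\qquad u(0)=u_0.
\label{eq:kp}
\end{equation}
Its linear part multiplies $\hat u$ by $e^{it\omega}$, where $\omega=\xi^3-3\eta^2/\xi$. At $\zeta=\zeta_k$ we have $\omega=8\im k^3$. The natural class of solutions was constructed by Bourgain \cite{bourgain}.

\begin{thm}[Bourgain, 1993]
Equation \eqref{eq:kp} is globally well-posed for real $u_0\in L^2(\R^2)$. The solution lies in $C(\R;L^2)$ and has constant $L^2$ norm, and the map $u_0\mapsto u(t)$ is continuous on $L^2$. If $u_0\in H^N$, then $u\in C(\R;H^N)$.
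\label{thm:bourgain}
\end{thm}

The problem we address is to describe these solutions as $|t|\to\infty$. A solution is said to \emph{scatter} if $e^{-it\omega}\cF u(t)$ has a limit in $\cH$.

The inverse scattering method for \eqref{eq:kp} is due to Ablowitz, Bar Yaacov, and Fokas \cite{abf}, and Wickerhauser \cite{wickerhauser} justified it for small data. Grinevich \cite{grinevich} proved that the transform is nonsingular for smooth, real, exponentially decaying potentials of any size. Asymptotics for small localized solutions were found by Kiselev \cite{kiselev}, Hayashi and Naumkin \cite{hn}, and Wu \cite{wu}. Hadac, Herr, and Koch \cite{hhk} proved scattering for small data in the critical space $\dot H^{-1/2,0}$. For large solutions, monotonicity and virial arguments exclude certain compact solutions \cite{dbm} and give local decay along sequences of times \cite{mmpp}.

The closest result is the recent one of Chen \cite{chen}. He proves scattering in $L^2$ for localized real data of any size, including all Schwartz functions. He also constructs smooth data with a logarithmic moment whose solutions do not scatter. Thus a description of all $L^2$ solutions cannot be by linear waves alone, and to our knowledge none has been given.

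The difficulty is visible in \eqref{eq:heat}. At low frequencies, $\mu$ obeys the Cauchy--Riemann equation $(\partial_y-2k\partial_x)\mu\approx u\mu$. So $\mu$ should behave like the exponential of the Cauchy transform of an $L^2$ function. Such a function is in general unbounded, and it is defined only after a divergent constant has been removed.

Music \cite{music} overcame a similar difficulty for the Schr\"odinger operator at zero energy. Nachman \cite{nachman} had used a bounded positive solution to exclude exceptional points. Music showed that a positive solution with logarithmic growth does just as well, because the factorization by $\exp(\bar\partial^{-1}f)$, $f\in L^2$, of Brown and Uhlmann \cite{bu} tolerates slow growth. He then controlled the scattering transform by splitting a divergent constant off the Green's function. Like Music, we allow slowly growing solutions, here for the heat operator. Our first step rests on a determinant bound, obtained from a positive solution of the heat equation for many noncolliding particles.

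\begin{thm}
A real potential $u\in L^2(\R^2)$ has no exceptional points.
\label{thm:no-exc}
\end{thm}

The divergent constant enters the scattering transform as a phase. For $R\geq1$ define
\begin{equation}
\Theta_R[u](k)=-\frac1\pi\re\int_{1<|z|<R}\frac{u(x,y)}{x+2ky}\,dx\,dy.
\label{eq:Theta}
\end{equation}
This function is harmonic in $k$, and it is $O(\|u\|_{L^2}\sqrt{\log R})$ on compact subsets of $\Cp$. It need not converge as $R\to\infty$. For $u\in C_c^\infty$ we set
\[\cT u=e^{-i\Theta_\infty[u]}s.\]

\begin{thm}
The map $\cT$ extends to a continuous map from the real functions in $L^2(\R^2)$ into $\cH$. The extension is weakly sequentially continuous and satisfies $\|\cT u\|_{\cH}=\|u\|_{L^2}$.
\label{thm:plancherel}
\end{thm}

This should be compared with the Plancherel theorem of Nachman, Regev, and Tataru \cite{nrt} for the Davey--Stewartson equation, where no renormalization is needed. Our use of $L^4$ norms in the proof follows theirs. The phase that we removed reappears in the evolution, and we obtain our main result.

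\begin{thm}
For every real $u_0\in L^2(\R^2)$, the solution of \eqref{eq:kp} satisfies
\[\lim_{t\to\pm\infty}\left\|\cF u(t)-e^{it\omega+i\Theta_{|t|}[u_0]}\,\cT u_0\right\|_{\cH}=0.\]
\label{thm:main}
\end{thm}

No smallness, regularity, decay, or zero mean condition is imposed. We do not obtain a rate of convergence, and we do not address the injectivity of $\cT$. The theorem has the following consequences.

\begin{cor}
Let $u$ be the solution with real data $u_0\in L^2(\R^2)$.
\begin{enumerate}
\item If $r(t)=o(|t|)$, then $\sup_{z_0}\int_{|z-z_0|<r(t)}u(t,z)^2\,dz\to0$ as $|t|\to\infty$.
\item The solution scatters, in either time direction, if and only if $e^{i\Theta_R[u_0]}$ converges locally in measure on $\{\cT u_0\neq0\}$ as $R\to\infty$. The two limits then agree. This is the case if $u_0\in L^p$ for some $1\leq p<2$, and also if $u_0(-z)=u_0(z)$.
\item Let $W\geq1$ be measurable and locally bounded on $[0,\infty)$, and let $L^2_W$ consist of the real $u_0$ with $\int W(|z|)u_0^2\,dz<\infty$. If
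\begin{equation}
\int_1^\infty\frac{dr}{rW(r)}<\infty,
\label{eq:weight}
\end{equation}
then all data in $L^2_W$ scatter. If \eqref{eq:weight} fails, then the data that scatter form a meager subset of $L^2_W$.
\end{enumerate}
\label{cor:main}
\end{cor}

In particular, generic $L^2$ solutions do not scatter, and the weight $W(r)=\log^p(e+r)$ guarantees scattering exactly when $p>1$.

Section 2 sets up the function spaces and the basic estimates. In Section 3 we prove Theorem \ref{thm:no-exc}, together with a version for slowly growing solutions. Section 4 constructs these solutions and proves Theorem \ref{thm:plancherel}. The last section treats the evolution and proves Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Preliminaries}

We write $\|f\|_p$ for the $L^p(\R^2)$ norm and $D=-i\nabla$. We fix a smooth radial function $0\leq\chi\leq1$ which equals one on the unit disk and is supported in the disk of radius two. Throughout, $\Omega$ is a closed disk in $\Cp$ and $\Omega'\subset\Cp$ is a slightly larger concentric one. Constants may depend on $\Omega$ and on an upper bound $M$ for $\|u\|_2$. Dependence on other parameters is shown by subscripts.

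The following facts on regularized determinants are in \cite[Chapter 9]{simon} and \cite[Section XI.6]{ds}.

\begin{lem}
For a Hilbert--Schmidt operator $A$ with eigenvalues $\lambda_j$, let $\dett(1-A)=\prod(1-\lambda_j)e^{\lambda_j}$. This is continuous in the Hilbert--Schmidt norm and is nonzero exactly when $1-A$ is invertible. We have $|\dett(1-A)|\leq e^{\|A\|_{\HS}^2/2}$. If $1-A$ is invertible and $B$ has finite rank, then
\begin{gather}
\|(1-A)^{-1}\|\,|\dett(1-A)|\leq e^{(1+\|A\|_{\HS}^2)/2},\label{eq:carleman}\\
d\log\dett(1-A)=-\tr\left[((1-A)^{-1}-1)\,dA\right],\label{eq:dlog}\\
\dett(1-A+B)=\dett(1-A)\det(1+(1-A)^{-1}B)\,e^{-\tr B}.\label{eq:rank}
\end{gather}
\label{lem:det}
\end{lem}

In terms of $\mu$, the heat equation reads $L_k\mu=u\mu$, where
\[L_k=\partial_y-\partial_x^2-2k\partial_x\quad\mbox{has symbol}\quad P_k(\zeta)=\xi(\xi+2b)+i(\eta-2a\xi).\]
The symbol vanishes at $0$ and $\zeta_k$, and $P_k(\zeta_k-\zeta)=\overline{P_k(\zeta)}$. For $k\in\Omega'$, the modulus $|P_k|$ is comparable to the distance to $\{0,\zeta_k\}$ on bounded sets, and to $\xi^2+|\eta|$ near infinity. So $1/P_k$ is locally integrable, and near infinity $1/P_k\in L^2$ and $\xi/P_k\in L^4$.

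Let $G_k=P_k(D)^{-1}$. As in Haberman and Tataru \cite{ht}, we use the spaces $Y$ and $Y^*$ with norms $\||P_k|^{1/2}\hat f\|_2$ and $\||P_k|^{-1/2}\hat f\|_2$. Then $G_k:Y^*\to Y$ is unitary. We also let $Z=G_kL^{4/3}$, with norm $\|L_kf\|_{4/3}$.

\begin{lem}
The following hold uniformly for $k\in\Omega'$.
\begin{enumerate}
\item We have $Z\subset Y\subset L^4\cap H^{1/2}_{\mathrm{loc}}$ and $\partial_xY\subset L^2+L^4$. Both $L^{4/3}$ and $\partial_x(L^{4/3}\cap L^2)$ are contained in $Y^*$. If $f\in L^4$ and $L_kf\in Y^*$, then $f\in Y$.
\item If $v\in L^\infty$, $\nabla v\in L^2\cap L^4$, and $v_{xx}\in L^2$, then multiplication by $v$ is bounded on $Z$.
\item Multiplication by $v$, as an operator from $Y$ to $Y^*$, has Hilbert--Schmidt norm at most $C(\|\hat v\|_2+\|\hat v\|_\infty)$. If $\hat v$ vanishes within distance $\rho$ of $0$ and $\pm\zeta_k$, this norm is at most $C_\rho\|v\|_2$.
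\end{enumerate}
\label{lem:spaces}
\end{lem}
\begin{proof}
Splitting $\hat f$ according to the nearest zero of $P_k$ gives $Y\subset\dot H^{1/2}+e_k\dot H^{1/2}\subset L^4$. At high frequency, $|\xi|+|\zeta|^{1/2}\leq C|P_k|^{1/2}$. The embeddings in part 1 follow from these facts and duality. If $f\in L^4$ and $L_kf\in Y^*$, then $f-G_kL_kf$ is an $L^4$ function with finite Fourier support, so it is zero.

Part 2 follows from $L_k(vf)=vL_kf+(L_kv)f-2v_xf_x$ and part 1.

In part 3, the square of the norm is a constant times
\[\iint\frac{|\hat v(\zeta-\zeta')|^2}{|P_k(\zeta)||P_k(\zeta')|}\,d\zeta\,d\zeta'.\]
Write $|P_k|^{-1}=p_1+p_2$, where $p_1\in L^1$ is supported within $\rho/2$ of the zeros and $p_2\in L^2\cap L^\infty$. The terms containing $p_2$ are at most $C_\rho\|\hat v\|_2^2$. The remaining term is at most $\|p_1\|_1^2\|\hat v\|_\infty^2$, and it vanishes under the support condition.
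\end{proof}

We will perturb $L_k$ by bounded operators $B:Y\to L^{4/3}$. Examples are multiplication by $v\in L^2$, and $v\partial_x$ with $v\in L^2\cap L^4$. The identities
\[(L_k-B)^{-1}=G_k+(L_k-B)^{-1}BG_k,\qquad L_k(L_k-B)^{-1}=1+B(L_k-B)^{-1}\]
show that $L_k-B$ is invertible from $Z$ to $L^{4/3}$ exactly when it is invertible from $Y$ to $Y^*$. A bound for either inverse gives a bound for the other. We then simply call $L_k-B$ invertible.

Let $g_k$ be the convolution kernel of $G_k$, and let $H=1_{y>0}(4\pi y)^{-1/2}e^{-x^2/4y}$ be the heat kernel. Inverting the Fourier transform first in $\eta$ gives
\begin{equation}
\Gamma_k:=E_kg_k=H-\frac1{2\pi i}\int_{\bar k}^kE_\kappa\,d\kappa.
\label{eq:kernel}
\end{equation}
This kernel is real. The part of $1/P_k$ where $|P_k|\leq1$ has $L^1$ norm at most $C\langle b\rangle^{-1}$. The square of the $L^2$ norm of the rest is at most $C\int(1+|\xi(\xi+2b)|)^{-1}d\xi$. Hence, for every bounded set $Q$,
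\begin{equation}
\|g_k\|_{L^2(Q)}\leq C_Q\langle b\rangle^{-2/5}\qquad\mbox{for all }k\in\Cp.
\label{eq:gk}
\end{equation}

Next we introduce the slowly growing factor. For real $u\in L^2$ and $0<\delta\leq1$, write $u_\flat=\chi(D/\delta)u$ and $u_\sharp=u-u_\flat$. Let $p_k=i(\eta-2k\xi)$, so that $|p_k|$ is comparable to $|\zeta|$, and define
\begin{equation}
\beta(z,k)=\frac1{4\pi^2}\int\frac{e^{i\zeta\cdot z}-1}{p_k(\zeta)}\,\hat u_\flat(\zeta)\,d\zeta,\qquad\sigma=e^{\beta-\bar\beta}.
\label{eq:beta}
\end{equation}
Then $\beta$ is holomorphic in $k\in\Cp$ and $\beta_y-2k\beta_x=u_\flat$. Plancherel's theorem and the Cauchy--Schwarz inequality give
\begin{equation}
\begin{gathered}
\|\nabla\beta\|_2\leq C\|u\|_2,\qquad\|\nabla\beta\|_\infty+\|\beta_{xx}\|_2\leq C\delta\|u\|_2,\\
|\beta(z,k)-\beta(z',k)|\leq C\|u\|_2\log^{1/2}(2+|z-z'|).
\end{gathered}
\label{eq:beta-est}
\end{equation}
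The $k$ derivatives obey the same bounds. The last bound is the analogue of the estimate of Brown and Uhlmann \cite{bu} on which Music's Liouville theorem is based.

The constant subtracted in \eqref{eq:beta} is responsible for the phase. When the integral converges, put
\[\gamma_R[u](k)=2\im\frac1{4\pi^2}\int\frac{\chi(R\zeta)\hat u(\zeta)}{p_k(\zeta)}\,d\zeta,\qquad R\geq1.\]
A difference $\gamma_R-\gamma_{R'}$ makes sense on all of $L^2$, with norm at most $C(1+|\log(R/R')|)^{1/2}$.

The kernel of $p_k(D)^{-1}$ is $i/(2\pi(x+2ky))$. If we apply $\chi(RD)$ to this kernel and subtract its restriction to $|z|>R$, we obtain a function of the form $R^{-1}\kappa(z/R)$. Here $\kappa$ is bounded, is $O(|z|^{-2})$, and depends continuously on $k$ in $L^2$. Therefore, for $u\in C_c^\infty$,
\begin{equation}
\gamma_R[u]=\Theta_\infty[u]-\Theta_R[u]+\varepsilon_R[u],
\label{eq:gamma}
\end{equation}
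where $\varepsilon_R$ is bounded on $L^2$. For each $u\in L^2$ we have $\varepsilon_R[u]\to0$ as $R\to\infty$, locally uniformly in $k$.

Finally, we need one oscillatory integral.

\begin{lem}
There is $\epsilon_0>0$ with the following property. If $|t|\geq1$, $z\in\R^2$, and $\theta$ is a real harmonic function with $|\theta|\leq\epsilon_0(|t|+|z|)$ on $\Omega'$, then for $A$ supported in $\Omega$,
\[\left|\int e^{i(t\omega+\zeta_k\cdot z+\theta(k))}A(k)\,dk\right|\leq\frac{C|t|}{t^2+|z|^2}\|A\|_{C^3}.\]
\label{lem:osc}
\end{lem}
\begin{proof}
Use $\zeta_k$ as the variable of integration. The derivatives of $\theta$ are $O(\epsilon_0(|t|+|z|))$. If $|z|\geq C_0|t|$ with $C_0$ large, the gradient of the phase has length at least $|z|/2$, and we integrate by parts twice. Otherwise the phase is $t$ times a function which is bounded in $C^4$. Its Hessian determinant is close to that of $\omega$, which equals $-36$. For such phases the integral is at most $C|t|^{-1}\|A\|_{C^3}$ by the stationary phase estimate; see \cite{abz}.
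\end{proof}

\section{Absence of exceptional points}

Let $u\in C_c^\infty$ be real and supported in a bounded open set $Q$. Let $K_k$ be the operator $f\mapsto\Gamma_k*(uf)$ on $L^2(Q)$. By \eqref{eq:kernel} it is Hilbert--Schmidt and depends smoothly on $k$ up to the real axis. Put
\[d(k,u)=\dett(1-K_k).\]
Conjugation by $E_k$ turns $K_k$ into $G_ku$ followed by restriction to $Q$. Since $AB$ and $BA$ have the same nonzero eigenvalues with the same multiplicities, $d(k,u)$ is also the determinant $\dett(1-G_ku)$ on $Y$.

Determinants of this kind serve as conserved quantities in \cite{kvz}. We show that this one is computed by a positive solution of a heat equation. The positivity is that of Karlin and McGregor \cite{km}.

\begin{lem}
For $k\in\Cp$ and real $u\in C_c^\infty$ we have $d(k,u)\geq1$. The function $\alpha(k,u)=\log d(k,u)$ is convex in $u$.
\label{lem:convex}
\end{lem}
\begin{proof}
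Since $\Gamma_{a+ib}(x,y)=e^{ax+a^2y}\Gamma_{ib}(x+2ay,y)$, a shear reduces us to $a=0$. Let $n$ be a large odd integer, and set
\[\Lambda=\frac{\pi n}b,\qquad b_j=\frac{2\pi}\Lambda\left(j-\frac{n+1}2\right),\qquad\varphi_j=E_{ib_j},\qquad 1\leq j\leq n.\]
The functions $\varphi_j$ have period $\Lambda$ in $x$. Let $H_\Lambda$ be the periodization of $H$, and let $d_n$ be the determinant obtained when $\Gamma_k$ is replaced by
\[H_\Lambda-\frac1\Lambda\sum_{j=1}^n\varphi_j.\]
The sum is a Riemann sum for the integral in \eqref{eq:kernel}. So the difference of the two kernels tends to zero locally uniformly, and $d_n\to d$.

Choose $y_0$ so that $Q\subset\{|y|<y_0\}$, and extend $u$ with period $\Lambda$ in $x$. Let $\psi_j$ be the periodic solution of the heat equation with this potential which equals $\varphi_j$ for $y\leq-y_0$. The operator $f\mapsto H_\Lambda*(uf)$ has no nonzero eigenvalues, by uniqueness for the heat equation. Therefore \eqref{eq:rank} gives
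\begin{align*}
e^{\frac b\pi\int_Qu}\,d_n&=\det\left(\delta_{ij}+\frac1\Lambda\int_Q\varphi_i^{-1}u\psi_j\,dz\right)\\
&=\det\left(\frac1\Lambda\int_0^\Lambda(\varphi_i^{-1}\psi_j)(x,y_0)\,dx\right).
\end{align*}
The second equality holds because $\varphi_i^{-1}$ solves the free adjoint equation. Expanding the last determinant, we get
\begin{equation}
e^{\frac b\pi\int_Qu}\,d_n=\Lambda^{-n}\int_{0<x_1<\dots<x_n<\Lambda}\det\varphi_i^{-1}(x_l,y_0)\,\det\psi_j(x_l,y_0)\,d\mathbf x.
\label{eq:andreief}
\end{equation}

Let $\mathcal W=\{x_1<\dots<x_n<x_1+\Lambda\}$ and $c_n=(2i)^{n(n-1)/2}$. The Vandermonde formula gives
\[\det\varphi_j(x_l,y)=c_ne^{-y\sum b_j^2}\prod_{l<l'}\sin\frac{\pi(x_{l'}-x_l)}\Lambda,\]
and the product is positive in $\mathcal W$. In the same way, the first determinant in \eqref{eq:andreief} is $\bar c_n$ times a positive function. The function $\Psi=c_n^{-1}\det\psi_j(x_l,y)$ solves
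\[\Psi_y=\Delta_{\mathbf x}\Psi+\sum_lu(x_l,y)\Psi.\]
It vanishes on $\partial\mathcal W$, and at $y=-y_0$ it is positive in $\mathcal W$ and independent of $u$. By the Feynman--Kac formula in $\mathcal W$, the right side of \eqref{eq:andreief} has the form
\[\int\exp\left(\sum_l\int_{-y_0}^{y_0}u(x_l(y),y)\,dy\right)d\mathbb P,\]
where $\mathbb P$ is a nonzero positive measure on paths which does not depend on $u$.

Thus $d_n>0$, and $\log d_n$ is convex in $u$ by H\"older's inequality. Since $\log d_n(\tau u)=O(\tau^2)$ as $\tau\to0$, convexity gives $d_n\geq1$. Now let $n\to\infty$.
\end{proof}

By Lemma \ref{lem:spaces}, the conclusions extend to real Schwartz potentials, with the determinant taken on $Y$. In particular $L_k-v$ is invertible for such potentials $v$. We will use convexity in the following relative form.

\begin{cor}
If $v$ and $w$ are real Schwartz functions, then
\[\dett(1-(L_k-v)^{-1}w)\geq1.\]
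\label{cor:relative}
\end{cor}
\begin{proof}
The function $\log\dett(1-\tau(L_k-v)^{-1}w)$ of $\tau\in\R$ vanishes to first order at $\tau=0$. By \eqref{eq:dlog}, its second derivative is
\[-\tr\left[((L_k-v-\tau w)^{-1}w)^2\right]=\frac{d^2}{d\tau^2}\alpha(k,v+\tau w)\geq0.\qedhere\]
\end{proof}

We now allow the solutions to grow like $e^\beta$. Conjugating by this factor gives
\begin{align*}
\cL_0&=e^{-\beta}(L_k-u_\flat)e^\beta=L_k-2\beta_x\partial_x-\beta_{xx}-\beta_x^2,\\
\cL&=e^{-\beta}(L_k-u)e^\beta=\cL_0-u_\sharp.
\end{align*}
The coefficient $\beta_x$ is not small in $L^2$, so $\cL_0$ is not a small perturbation of $L_k$. In the next lemma, $u_\flat$ may be any real function with $\|u_\flat\|_2\leq M$ and Fourier support in $\{|\zeta|\leq2\delta\}$.

\begin{lem}
There are $\delta_0>0$ and $C$ such that $\cL_0$ is invertible, with $\|\cL_0^{-1}\|\leq C$, whenever $\delta\leq\delta_0$ and $k\in\Omega'$.
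\label{lem:gauge}
\end{lem}
\begin{proof}
We have $\bar\beta_y-2k\bar\beta_x=u_\flat-4ib\bar\beta_x$. Hence $\cL_0\bar\sigma=\bar\sigma\cL_0'$, where
\[\cL_0'=e^{-\bar\beta}(L_k-u_\flat)e^{\bar\beta}=L_k-2\bar\beta_x(\partial_x+2ib)-\bar\beta_{xx}-\bar\beta_x^2.\]
Let $\Pi$ be a smooth compactly supported Fourier cutoff, equal to one near $\zeta_k$ and to zero near $0$. The operator
\[\mathcal R=G_k(1-\Pi)+\bar\sigma G_k\Pi\sigma\]
is bounded from $L^{4/3}$ to $Z$ by Lemma \ref{lem:spaces}, and
\[\cL_0\mathcal R-1=(\bar\sigma\Pi\sigma-\Pi)+(\cL_0-L_k)G_k(1-\Pi)+\bar\sigma(\cL_0'-L_k)G_k\Pi\sigma.\]
The first term has norm at most $C\|\nabla\sigma\|_\infty$ on $L^{4/3}$. Inspection of the symbols shows that $\partial_xG_k(1-\Pi)$ and $(\partial_x+2ib)G_k\Pi$ map $Y^*$ to $L^2$. So the other two terms have norm at most $C(\|\beta_x\|_4+\|\beta_{xx}\|_2+\|\beta_x^2\|_2)$. By \eqref{eq:beta-est}, the total is at most $C\delta^{1/2}$.

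For small $\delta$ it follows that $\cL_0:Z\to L^{4/3}$ has a right inverse of bounded norm. The same is true with $\tau u_\flat$ in place of $u_\flat$, for $0\leq\tau\leq1$. The index is constant along this path of surjective operators, and it is zero at $\tau=0$. Thus $\cL_0$ is injective.
\end{proof}

The next lemma is our Liouville theorem for slowly growing solutions.

\begin{lem}
There is $\epsilon>0$, independent of $\delta\leq\delta_0$, such that the following holds. If $u$ is real, $\|u\|_2\leq M$, $k\in\Omega'$, and
\begin{equation}
\|\hat u\|_{L^2(|\zeta-\zeta_k|<r)}\leq\epsilon,
\label{eq:nonconc}
\end{equation}
then $\cL$ is invertible and $\|\cL^{-1}\|\leq C_{\delta,r}$. In particular, for every real $u$ with $\|u\|_2\leq M$ and every $k\in\Omega'$, the equation $\cL f=0$ has no nonzero solution $f\in L^4$.
\label{lem:resolvent}
\end{lem}
\begin{proof}
Write $u_\sharp=v+w$, where $v$ is the part with frequencies within distance $r$ of $\pm\zeta_k$. Both parts are real. For small $\epsilon$, the operator $\cL_0-v$ has an inverse of bounded norm by Lemma \ref{lem:gauge}. By Lemma \ref{lem:spaces}, the operator $A=(\cL_0-v)^{-1}w$ on $Y$ satisfies $\|A\|_{\HS}\leq C_{\delta,r}$. In view of \eqref{eq:carleman}, it suffices to show $\dett(1-A)\geq1$.

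This determinant depends continuously on $u_\flat,v,w\in L^2$, subject to the conditions on their Fourier supports. So we may assume that all three are Schwartz functions. Then $\beta$ is bounded, and $e^{\pm\beta}$ are bounded multipliers on $Z$ and on $L^{4/3}$. Hence $A$ is similar on $Z$ to $(L_k-u_\flat-v)^{-1}w$. Both operators map $Y$ into $Z$, so they have the same nonzero eigenvalues on $Y$, with multiplicity. Corollary \ref{cor:relative} gives the inequality.

For a given $u$, condition \eqref{eq:nonconc} holds when $r$ is small. If $f\in L^4$ and $\cL f=0$, then
\[L_kf=2\partial_x(\beta_xf)+(u_\sharp-\beta_{xx}+\beta_x^2)f\in Y^*.\]
Thus $f\in Y$, and so $f=0$.
\end{proof}

If $u_n\to u$ in $L^2$, then \eqref{eq:nonconc} holds for all $n$ and all $k\in\Omega'$ with a single $r$. For bounded sequences we have the following substitute.

\begin{cor}
Let $u_n$ be real with $\|u_n\|_2\leq M$. After passing to a subsequence, almost every point of $\Omega$ has a neighborhood $U\subset\Omega$ such that, for every $\delta\leq\delta_0$, the inverses $\cL_n^{-1}$ are uniformly bounded for $k\in U$ and large $n$.
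\label{cor:good}
\end{cor}
\begin{proof}
We may assume that $|\hat u_n|^2d\zeta$ converges vaguely to a finite measure. If $k_0$ is interior to $\Omega$ and $\zeta_{k_0}$ is not one of the countably many atoms of this measure, then \eqref{eq:nonconc} holds near $k_0$ for some $r$ and all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:no-exc}]
Fix $k$ and write $u=v+w$, where $w\in C_c^\infty$ is real and $\|v\|_2$ is so small that $L_k-v$ is invertible. Approximating $v$ by Schwartz functions in Corollary \ref{cor:relative}, we find $\dett(1-(L_k-v)^{-1}w)\geq1$. Thus $L_k-u$ is invertible. A solution $f\in L^4$ of $L_kf=uf$ belongs to $Y$ by Lemma \ref{lem:spaces}, and so it vanishes.
\end{proof}

\section{Renormalization of the scattering transform}

We begin with the Plancherel identity for test functions. Let
\[\mathcal G(k,k')=\frac1{2\pi}\log\frac{|k-\bar k'|}{|k-k'|}\]
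be the Green's function of $\Cp$. By the Riesz decomposition, a bounded superharmonic function on $\Cp$ which vanishes continuously on $\R$ is the Green potential of its Riesz measure.

\begin{lem}
For real $u\in C_c^\infty$, equation \eqref{eq:dbar} holds, $\|s\|_{\cH}=\|u\|_2$, and
\begin{equation}
\alpha(k,u)=\frac1{\pi^2}\int_{\Cp}\mathcal G(k,k')|s(k')|^2\,dk'.
\label{eq:potential}
\end{equation}
\label{lem:trace}
\end{lem}
\begin{proof}
We have $\psi=E_k+\Gamma_k*(u\psi)$, and \eqref{eq:kernel} gives
\[\partial_k\Gamma_k=-\frac{E_k}{2\pi i},\qquad\bar\partial_k\Gamma_k=\frac{E_{\bar k}}{2\pi i}.\]
Since $\Gamma_k$ and $u$ are real, $\bar\psi$ solves the same integral equation with $E_{\bar k}$ in place of $E_k$. Differentiating gives $\bar\partial_k\psi=(2\pi i)^{-1}s\bar\psi$, which is \eqref{eq:dbar}. By \eqref{eq:dlog} and \eqref{eq:dbar},
\[\partial_k\alpha=\frac1{2\pi i}\int u(\mu-1)\,dz,\qquad\bar\partial_k\partial_k\alpha=-\frac{|s|^2}{4\pi^2}.\]
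The function $\alpha$ is bounded by Lemma \ref{lem:convex} and \eqref{eq:gk}. It vanishes on $\R$, where $\Gamma_k=H$ and $K_k$ has no nonzero eigenvalues. This proves \eqref{eq:potential}. The same computation shows that $\alpha_2=-\frac12\tr K_k^2$ is given by \eqref{eq:potential} with $\cF u$ in place of $s$.

For $k'=a'+ib'$ we have $4\pi\mathcal G(ir,k')=\log(1+4rb'/|ir-k'|^2)$. It follows that
\[\frac\pi R\int_R^{2R}r\,\mathcal G(ir,k')\,dr\]
is at most $Cb'$ and tends to $b'$ as $R\to\infty$. By \eqref{eq:gk}, $|\alpha-\alpha_2|\leq Cr^{-6/5}$ at $k=ir$ for large $r$. So the averages of $r\alpha(ir)$ and $r\alpha_2(ir)$ over $[R,2R]$ have the same limit. Fatou's lemma shows that $s\in\cH$, and dominated convergence then gives $\|s\|_{\cH}=\|\cF u\|_{\cH}$.
\end{proof}

It is convenient to normalize the transform at an arbitrary scale $R\geq1$. For $u\in C_c^\infty$, put $\cT_Ru=e^{-i\gamma_R[u]}s$. By \eqref{eq:gamma},
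\begin{equation}
\cT_Ru=e^{i(\Theta_R-\varepsilon_R)[u]}\cT u=e^{i(\gamma_{R'}-\gamma_R)[u]}\cT_{R'}u.
\label{eq:TR}
\end{equation}
The exponents here are bounded linear functionals of $u\in L^2$, locally uniformly in $k$. So it is enough to extend one of these maps, and we choose $\cT_{1/\delta}$.

We first construct the slowly growing solutions. Let $u$ be real with $\|u\|_2\leq M$, and let $0<\rho\leq\delta\leq\delta_0$. Decreasing $\delta_0$, we may assume $|\zeta_k|\geq5\delta_0$ on $\Omega'$. Put
\[V=u_\sharp+\beta_{xx}+\beta_x^2,\qquad V^*=u_\sharp-\bar\beta_{xx}+\bar\beta_x^2,\]
so that $\cL=L_k-2\beta_x\partial_x-V$. We also define
\[\phi=G_k(u_\sharp+\beta_{xx}),\qquad\phi^*=\bar e_k\,\overline{P_k}(D)^{-1}(u_\sharp-\bar\beta_{xx}).\]
The second function solves $L_k^t\phi^*=\bar e_k(u_\sharp-\bar\beta_{xx})$, where $L_k^t$ is the transpose of $L_k$. We separate the singularity at $\zeta_k$ by writing
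\[\phi=\phi_1+e_k\phi_2,\qquad e_k\phi_2=\chi((D-\zeta_k)/\rho)G_ku.\]

The regular part is $\phi_1=a_k(D)u$. The symbol $a_k$ depends smoothly on $k$ with values in $L^2$, the function $\langle\xi\rangle a_k$ depends continuously on $k$ with values in $L^4$, and $\langle\zeta\rangle a_k$ is bounded. Therefore
\begin{equation}
\|\phi_1\|_{C^2(\Omega';L^\infty)}+\|\phi_1\|_4+\|\partial_x\phi_1\|_4+\|\phi_1\|_{H^1}\leq C_{\delta,\rho}\|u\|_2.
\label{eq:phi1}
\end{equation}

The singular part is measured by
\[N_\rho(k)=\left\|\frac{\hat u(\zeta)}{|\zeta-\zeta_k|}\right\|_{L^{4/3}(|\zeta-\zeta_k|<2\rho)}+\|\hat u\|_{L^2(|\zeta-\zeta_k|<2\rho)}.\]
The $4/3$ power of the first term is a convolution of $|\hat u|^{4/3}\in L^{3/2}$ with a truncation of $|\zeta|^{-4/3}$. The Hardy--Littlewood--Sobolev inequality and Young's inequality give
\begin{equation}
\|N_\rho\|_{L^4(\Omega)}\leq C\|u\|_2,\qquad\|N_\rho\|_{L^2(\Omega)}\leq C\rho^{1/2}\|u\|_2.
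\label{eq:N}
\end{equation}
By the Hausdorff--Young inequality,
\begin{equation}
\|\phi_2\|_4+\|\nabla\phi_2\|_{L^2\cap L^4}\leq CN_\rho,\qquad\|\phi^*\|_4\leq C_\delta(\|u\|_2+N_\delta).
\label{eq:phi2}
\end{equation}
So all of these functions are defined for almost every $k$.

We have $\cL(1+\phi)=-F$, where $F=\beta_x^2+2\beta_x\phi_x+V\phi$ satisfies
\begin{equation}
\|F\|_{4/3}\leq C\left(\|\beta_x\|_{8/3}^2+\|\phi_1\|_4+\|\partial_x\phi_1\|_4+N_\rho\right).
\label{eq:F}
\end{equation}
Set
\[m=\cL^{-1}F\in Z,\qquad\nu=1+\phi+m.\]
By Lemma \ref{lem:resolvent}, $\nu$ is the unique solution of $\cL\nu=0$ with $\nu-1\in L^4$. The function $E_ke^\beta\nu$ solves the heat equation and is our replacement for \eqref{eq:heat}.

The leading term of the scattering transform will be a Fourier transform twisted by $\sigma$:
\[I[f](k)=\int\overline{e_k(z)}\,\sigma(z,k)f(z,k)\,dz.\]

\begin{lem}
We have $\|I[f]\|_{L^2(\Omega)}\leq C\|f\|_{C^2(\Omega';L^2)}$, with $C$ independent of $\delta$. If $u_n\to u$ in $L^2$, then $I_n[f]\to I[f]$ in $L^2(\Omega)$.
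\label{lem:pdo}
\end{lem}
\begin{proof}
After multiplying by a cutoff in $k$, we may expand $f$ in a Fourier series in $k$ with coefficients summable in $L^2$. So we may assume that $f$ does not depend on $k$. Let $\varphi\geq0$ be smooth, supported in $\Omega'$, and equal to one on $\Omega$. The quadratic form $\int\varphi|I[f]|^2dk$ has kernel
\[\int\varphi(k)e^{-i\zeta_k\cdot(z-z')}\sigma(z,k)\overline{\sigma(z',k)}\,dk.\]
By \eqref{eq:beta-est} and three integrations by parts, this is at most
\[C\langle z-z'\rangle^{-3}\log^{3/2}(2+|z-z'|).\]
Schur's test gives the bound. Since $\sigma_n\to\sigma$ locally uniformly, the last claim holds for compactly supported $f$, and the general case follows from the bound.
\end{proof}

Write $u_\sharp-\bar\beta_{xx}=\nabla\cdot X$, where $X=\nabla\Delta^{-1}u_\sharp-(\bar\beta_x,0)$ and $\|X\|_2\leq C_\delta\|u\|_2$. Define
\[J(k)=\int\left(-X\cdot\nabla(\sigma\phi_2)+\phi^*L_k(\sigma m)+\bar\beta_x^2\sigma(\phi_2+\bar e_km)\right)dz.\]
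H\"older's inequality, Lemma \ref{lem:spaces}, and \eqref{eq:phi2} give
\begin{equation}
|J|\leq C_\delta\left(N_\rho+(1+N_\delta)\|\cL^{-1}\|\,\|F\|_{4/3}\right).
\label{eq:J}
\end{equation}

\begin{lem}
The map $\cT_{1/\delta}$ extends continuously from the real functions with $\|u\|_2\leq M$ into $L^2(\Omega)$. The extension satisfies
\begin{equation}
\cT_{1/\delta}u=I[V^*(1+\phi_1)]+J
\label{eq:formula}
\end{equation}
and, in the sense of distributions in $z$ and in the interior of $\Omega$,
\begin{equation}
\bar\partial_k\nu=\frac{\cT_{1/\delta}u}{2\pi i}\,e_k\,\bar\sigma\,\bar\nu.
\label{eq:dbar-nu}
\end{equation}
\label{lem:formula}
\end{lem}
\begin{proof}
First let $u\in C_c^\infty$, and put $\beta_0=p_k(D)^{-1}u_\flat$. This differs from $\beta$ by a function of $k$, and $e^{\beta_0-\bar\beta_0}=e^{i\gamma_{1/\delta}[u]}\sigma$. Its derivatives of order $j$ are $O(|z|^{-1-j})$, so $V^*\in L^1$. Uniqueness gives $\mu=e^{\beta_0}\nu$. Since $\beta_0$ is holomorphic in $k$, equation \eqref{eq:dbar-nu} follows from \eqref{eq:dbar}.

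The function $h=\bar e_k(e^{-\bar\beta_0}-1)$ is $O(|z|^{-1})$, and a calculation gives
\[L_k^th=(u-V^*)\bar e_ke^{-\bar\beta_0}.\]
We pair this with $\chi_R\mu$, where $\chi_R=\chi(z/R)$, and integrate by parts. The commutator term $\int h[L_k,\chi_R]\mu$ tends to zero as $R\to\infty$. Indeed, $\mu-1$ and $\mu_x$ have integrable Fourier transforms and so vanish at infinity, and $\int hL_k\chi_R=O(1/R)$ because of the oscillating factor $\bar e_k$. We obtain $\int\mu L_k^th=\int hu\mu$. This says that $s=\int\bar e_ke^{-\bar\beta_0}V^*\mu$, or
\[\cT_{1/\delta}u=\int\bar e_k\sigma V^*(1+\phi_1+e_k\phi_2+m)\,dz.\]
In the term with $\phi_2$ we substitute $V^*=\nabla\cdot X+\bar\beta_x^2$. In the term with $m$ we substitute $\bar e_kV^*=L_k^t\phi^*+\bar e_k\bar\beta_x^2$. Transposing gives \eqref{eq:formula}.

It remains to show that the right side of \eqref{eq:formula} is continuous in $u$. Let $u_n\to u$ in $L^2$. For the first term we use \eqref{eq:beta-est}, \eqref{eq:phi1}, and Lemma \ref{lem:pdo}. By Lemma \ref{lem:resolvent}, the operators $\cL_n^{-1}$ are uniformly bounded on $\Omega$, and so they converge in norm to $\cL^{-1}$. The functions $\phi_1$, $\phi_2$, $\phi^*$, $X$, and $\beta$ depend linearly on $u$. By \eqref{eq:phi1}--\eqref{eq:phi2}, the quantities
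\[\|\phi_{2,n}-\phi_2\|_4,\quad\|\nabla(\phi_{2,n}-\phi_2)\|_2,\quad\|\phi_n^*-\phi^*\|_4,\quad\|m_n-m\|_Z\]
tend to zero in $L^4(\Omega)$. Also $|\sigma_n|=1$, $\sigma_n\to\sigma$ pointwise, and the derivatives of $\beta_n$ converge in $L^2\cap L^\infty$. H\"older's inequality and dominated convergence now give $J_n\to J$ in $L^2(\Omega)$.

The same estimates show that $\nu_n-\nu\to0$ in $L^4(\R^2\times\Omega)$. So \eqref{eq:dbar-nu} passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plancherel}]
Since $\Omega$ and $M$ are arbitrary, Lemma \ref{lem:formula} and \eqref{eq:TR} extend $\cT$ and all the $\cT_R$ continuously from $L^2$ to $L^2_{\mathrm{loc}}(\Cp)$.

To prove the norm identity we must show that no mass is lost at the real axis or at infinity. Let $\Phi_j=b\min(1,j^2/|k|^2)$, and let $\Phi$ be either $\Phi_j$ or $\min(\Phi_j,1/j)$. Then $\Phi$ is bounded, superharmonic, and zero on $\R$, so it is the Green potential of a positive measure $\lambda$. For $u\in C_c^\infty$, equation \eqref{eq:potential} gives
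\[\int\Phi\,|\cT u|^2\,dk=\pi^2\int\alpha(k,u)\,d\lambda(k).\]
This is convex in $u$ by Lemma \ref{lem:convex}. Since $0\leq\Phi\leq b$, it lies between $0$ and $\frac{\pi^2}4\|u\|_2^2$. It is therefore Lipschitz on bounded sets in the $L^2$ norm, with a constant independent of $j$. The same Lipschitz bound holds for the difference of the two choices,
\[\mathcal E_j(u)=\int(\Phi_j-1/j)_+\,|\cT u|^2\,dk.\]
The weight in $\mathcal E_j$ has compact support in $\Cp$, so the bound extends to all real $u\in L^2$. The weights increase to $b$. By Lemma \ref{lem:trace}, $\mathcal E_j(u)\to\frac{\pi^2}4\|u\|_2^2$ on a dense set, and hence everywhere. Thus $\|\cT u\|_{\cH}=\|u\|_2$. Local convergence and convergence of the norms give continuity into $\cH$.

Now let $u_n\rightharpoonup u$. The phases in \eqref{eq:TR} converge locally uniformly, so it suffices to identify any weak limit $s_*$ of $\cT_{1/\delta}u_n$ in $L^2(\Omega)$. Pass to a subsequence and take $U$ as in Corollary \ref{cor:good}. By \eqref{eq:phi1}--\eqref{eq:F}, the functions $\nu_n-1$ are bounded in $L^4(\R^2\times U)$ and in $L^2(U;H^{1/2}_{\mathrm{loc}})$. By \eqref{eq:dbar-nu}, $\bar\partial_k\nu_n$ is locally bounded in $L^{4/3}$, and so is $\nabla_k\nu_n$. A subsequence of $\nu_n$ therefore converges in $L^2_{\mathrm{loc}}(\R^2\times U)$ to a function $\nu_*$.

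The functions $\beta_n$ converge to $\beta$ locally uniformly with all derivatives. Passing to the limit in $\cL_n\nu_n=0$, we get $\cL\nu_*=0$ and $\nu_*-1\in L^4$ for almost every $k\in U$. Lemma \ref{lem:resolvent} gives $\nu_*=\nu$. Passing to the limit in \eqref{eq:dbar-nu} and comparing with the same equation for $u$, we find
\[(s_*-\cT_{1/\delta}u)\,\bar\nu=0.\]
Since $\nu(\cdot,k)$ is not identically zero, $s_*=\cT_{1/\delta}u$ on $U$, and hence almost everywhere on $\Omega$.
\end{proof}

\section{Large-$t$ asymptotics of the solutions}

The proof of Theorem \ref{thm:main} has three parts. We first compute the evolution of the renormalized transform. We then use weak continuity to show that the solution does not concentrate anywhere, so that its transform is close to $I[u_\sharp]$. Finally we show that the factor $\sigma$ is nearly constant in the region $|z|\leq C|t|$.

For smooth solutions, Duhamel's formula reads
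\begin{equation}
\hat u(t,\zeta)=e^{it\omega}\hat u_0(\zeta)-3i\xi\int_0^te^{i(t-t')\omega}\,\widehat{u^2}(t',\zeta)\,dt'.
\label{eq:duhamel}
\end{equation}
By Theorem \ref{thm:bourgain} and approximation, every $L^2$ solution satisfies
\begin{equation}
|\hat u(t,\zeta)-e^{it\omega}\hat u_0(\zeta)|\leq3|t||\xi|\,\|u_0\|_2^2.
\label{eq:low}
\end{equation}

\begin{lem}
For real $u_0\in L^2$ and $|t|\geq1$,
\[\cT_{|t|}u(t)=e^{it\omega+i\theta_t}\,\cT_{|t|}u_0,\]
where $\theta_t$ is real and harmonic on $\Cp$ and tends to zero locally uniformly as $|t|\to\infty$.
\label{lem:evolution}
\end{lem}
\begin{proof}
Let $\mathcal B$ be the space of functions whose Fourier transforms are bounded and rapidly decreasing. It is contained in $L^2\cap Y^*$. For real $v\in\mathcal B$ with $\hat v$ continuous, put $\mu=1+(L_k-v)^{-1}v$ and $s=\widehat{v\mu}(\zeta_k)$. The inverse exists by the proof of Theorem \ref{thm:no-exc}. The Fourier transforms of $\chi(z/j)v\in C_c^\infty$ converge to $\hat v$ in $L^2\cap L^\infty$. It follows that $\cT_Rv=e^{-i\gamma_R[v]}s$ for these potentials as well.

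Suppose first that $u_0$ is the $x$ derivative of a real test function. Such data are dense. By \eqref{eq:duhamel}, $\hat u(t)$ is continuous and is bounded by $C_N|\xi|\langle\zeta\rangle^{-N}$, locally uniformly in $t$. Therefore $u$, $u_t$, $w=\partial_x^{-1}u_y$, and $w_y$ lie in $\mathcal B$, and $\hat u_t$ is continuous where $\xi\neq0$. By dominated convergence, $u$ is $C^1$ in $t$ with values in $L^2\cap Y^*$. So for fixed $k$, the function $f=\mu-1$ is $C^1$ in $t$ with values in $Y$. Similarly, $s$ is $C^1$ and $\dot s=\widehat{(u\mu)_t}(\zeta_k)$.

We have $P_k\hat f=\widehat{u\mu}$ and $P_k\hat f_t=\widehat{(u\mu)_t}$. Division by $P_k$ gains a power of $|\zeta|$ at infinity, and convolution with $\hat u$ or $\hat u_t$ preserves decay. By iteration, $L_kf$ and $L_kf_t$ lie in $\mathcal B$, and their Fourier transforms are continuous near $\zeta_k$.

Equation \eqref{eq:kp} says that $\partial_y-\partial_x^2-u$ commutes with
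\[\partial_t+4\partial_x^3+6u\partial_x+3u_x+3w.\]
Applying this operator to $\psi$ and subtracting $4k^3\psi$, we see that
\[f_t+4\left((\partial_x+k)^3-k^3\right)f+\left(6u(\partial_x+k)+3u_x+3w\right)\mu\]
is annihilated by $L_k-u$. It lies in $Y$, so it is zero. We multiply its Fourier transform by $P_k$ and let $\zeta\to\zeta_k$. The last term lies in $\mathcal B$ and contributes nothing. Since $i\xi+k=\bar k$ at $\zeta_k$, we obtain
\[\dot s=4(k^3-\bar k^3)s=i\omega s.\]
This proves the formula with $\theta_t=-\gamma_{|t|}[u(t)-u_0]$.

To estimate $\theta_t$, note that $|e^{it\omega}-1|^2\leq C(|t||\zeta|^2/|\xi|)^{1/2}$ for $|\zeta|\leq2$. In polar coordinates this gives
\[\int_{|\zeta|\leq2/|t|}\frac{|e^{it\omega}-1|^2}{|\zeta|^2}\,d\zeta\leq C.\]
Together with \eqref{eq:low}, it follows that
\[|\theta_t|\leq C\|\hat u_0\|_{L^2(|\zeta|\leq2/|t|)}+C|t|^{-1}\|u_0\|_2^2.\]
These bounds show that $\theta_t$ is defined for all $u_0\in L^2$ and, by dominated convergence, that it depends continuously on $u_0$. The general case now follows from Theorems \ref{thm:bourgain} and \ref{thm:plancherel}.
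\end{proof}

Call a bounded sequence $u_n$ in $L^2$ \emph{vanishing} if $u_n(\cdot+z_n)\rightharpoonup0$ for every choice of points $z_n$.

\begin{lem}
If $|t_n|\to\infty$, then $u(t_n)$ is vanishing.
\label{lem:vanishing}
\end{lem}
\begin{proof}
Translating a test function by $z_0$ multiplies $s$ by $e_k(z_0)$. It also adds $2\im\beta(z_0,k)$ to $\gamma_1$, where $\beta$ is taken with $\delta=1$. The resulting formula for $\cT_1$ extends to $L^2$ by continuity. Combining it with \eqref{eq:beta-est}, \eqref{eq:TR}, and Lemma \ref{lem:evolution}, we get
\[\cT_1[u(t_n,\cdot+z_n)]=e^{i(t_n\omega+\zeta_k\cdot z_n+\vartheta_n)}\,\cT_1u_0.\]
Here $\vartheta_n$ is harmonic and is $O(\log^{1/2}(|t_n|+|z_n|))$ on compact sets. The right side tends weakly to zero, by Lemma \ref{lem:osc} and the density of test functions in $\cH$. By Theorem \ref{thm:plancherel}, every weak limit point $v$ of $u(t_n,\cdot+z_n)$ satisfies $\|v\|_2=\|\cT_1v\|_{\cH}=0$.
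\end{proof}

\begin{lem}
Let $u_n$ be real and vanishing, with $\|u_n\|_2\leq M$. Take a subsequence and a set $U$ as in Corollary \ref{cor:good}. Then
\[\limsup_{n\to\infty}\left\|\cT_{1/\delta}u_n-I_n[(u_n)_\sharp]\right\|_{L^1(U)}\leq C\delta,\]
with $C$ independent of $\delta\leq\delta_0$.
\label{lem:linear}
\end{lem}
\begin{proof}
The vanishing condition implies that $\|p(D)u_n\|_\infty\to0$ for each symbol $p\in L^2$, uniformly on compact sets of symbols. We also have $\|p(D)u_n\|_4\to0$ for $p\in L^4$, uniformly on compact sets. For $p\in L^2\cap L^\infty$ this follows by interpolation, and in general it follows from $\|p(D)u\|_4\leq C\|p\|_4\|u\|_2$.

We drop the index $n$. For fixed $\delta$ and $\rho$, the functions $\beta_x$ and $\phi_1$ tend to zero in $C^2(\Omega';L^\infty)$. The norms $\|\beta_x\|_{8/3}$, $\|\phi_1\|_4$, and $\|\partial_x\phi_1\|_4$ tend to zero uniformly in $k$. By \eqref{eq:formula},
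\[\cT_{1/\delta}u-I[u_\sharp]=-I[\bar\beta_{xx}]+I[\bar\beta_x^2+V^*\phi_1]+J.\]
By Lemma \ref{lem:pdo} and \eqref{eq:beta-est}, the first term has norm at most $C\delta$ in $L^2(\Omega)$, and the second tends to zero. For the third, \eqref{eq:N}, \eqref{eq:F}, and \eqref{eq:J} give
\[\limsup_{n\to\infty}\|J\|_{L^1(U)}\leq C_{\delta,U}\,\rho^{1/2}.\]
The left side of the identity does not depend on $\rho$, so we may let $\rho\to0$.
\end{proof}

The function $\sigma$ is normalized at the origin. We renormalize it at scale $|t|$ by putting
\[\tilde\beta_t(z,k)=\frac1{4\pi^2}\int\frac{\chi(\zeta/\delta)e^{i\zeta\cdot z}-\chi(|t|\zeta)}{p_k(\zeta)}\,\hat u(t,\zeta)\,d\zeta,\qquad\tilde\sigma_t=e^{2i\im\tilde\beta_t}.\]
If $\sigma$ is the factor belonging to $u(t)$, then
\begin{equation}
\tilde\sigma_t=e^{i(\gamma_{1/\delta}-\gamma_{|t|})[u(t)]}\,\sigma.
\label{eq:sigma-t}
\end{equation}

\begin{lem}
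For fixed $\delta$, as $|t|\to\infty$,
\[\int_{\R^2}\|\tilde\sigma_t(z,\cdot)-1\|_{C^3(\Omega)}^2\,\frac{t^2\,dz}{(t^2+|z|^2)^2}\to0.\]
\label{lem:flat}
\end{lem}
\begin{proof}
The measure $d\lambda_t=t^2(t^2+|z|^2)^{-2}dz$ has total mass $\pi$. Since $\tilde\beta_t$ is holomorphic in $k$, the $C^3$ norm is at most $C(B+B^3)$, where $B=\|\tilde\beta_t(z,\cdot)\|_{L^6(\Omega')}$. So it suffices to show that $\int|\tilde\beta_t|^6d\lambda_t\to0$ uniformly for $k\in\Omega'$.

Fix $A\geq2$ and take $|t|>A/\delta$. Write $\tilde\beta_t=\beta_1+\beta_2$, where $\beta_1$ is the integral over $|\zeta|>A/|t|$. The Hausdorff--Young and H\"older inequalities give
\[\|\beta_1\|_6\leq C\|u_0\|_2\left\||\zeta|^{-1}\right\|_{L^3(|\zeta|>A/|t|)}\leq C(|t|/A)^{1/3}.\]
Hence $\int|\beta_1|^6d\lambda_t\leq CA^{-2}$.

For the other part, the Cauchy--Schwarz inequality gives
\[|\beta_2(z,k)|\leq C_A\log^{1/2}(2+|z|/|t|)\,\|\hat u(t)\|_{L^2(|\zeta|\leq A/|t|)}.\]
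By \eqref{eq:low}, the last norm is at most
\[\|\hat u_0\|_{L^2(|\zeta|\leq A/|t|)}+CA^2/|t|,\]
which tends to zero. Thus $\int|\beta_2|^6d\lambda_t\to0$. Now let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\Phi_t=t\omega+\Theta_{|t|}[u_0]$. The functions $e^{-i\Phi_t}\cF u(t)$ and $\cT u_0$ all have norm $\|u_0\|_2$ in $\cH$. It is therefore enough to prove weak convergence. Suppose that $|t_n|\to\infty$ and that $e^{-i\Phi_{t_n}}\cF u(t_n)\rightharpoonup s_*$. We must show $s_*=\cT u_0$.

Fix $\Omega$. Pass to a subsequence and choose $U$ as in Corollary \ref{cor:good} for the sequence $u(t_n)$. Let $\varphi\in C_c^\infty(U)$. In what follows, $t=t_n$. Lemma \ref{lem:evolution} and \eqref{eq:TR} give
\begin{equation}
\int\varphi\,e^{-i\Phi_t}\,\cT_{|t|}u(t)\,dk=\int\varphi\,e^{i(\theta_t-\varepsilon_{|t|}[u_0])}\,\cT u_0\,dk\to\int\varphi\,\cT u_0\,dk.
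\label{eq:limit}
\end{equation}

We compute the left side in a second way. By Lemma \ref{lem:vanishing}, the sequence $u(t_n)$ is vanishing. Lemma \ref{lem:linear}, \eqref{eq:TR}, and \eqref{eq:sigma-t} show that on $U$,
\[\cT_{|t|}u(t)=\int\bar e_k\,\tilde\sigma_t\,u(t)_\sharp\,dz+r_t,\qquad\limsup\|r_t\|_{L^1(U)}\leq C\delta.\]
Since $\cF u(t)_\sharp=\cF u(t)$ on $\Omega$, the left side of \eqref{eq:limit} equals
\[\int\varphi\,e^{-i\Phi_t}\cF u(t)\,dk+\int u(t)_\sharp\,h_t\,dz+\int\varphi\,e^{-i\Phi_t}r_t\,dk,\]
where
\[h_t(z)=\int e^{-i(\Phi_t+\zeta_k\cdot z)}\,\varphi(k)\,(\tilde\sigma_t(z,k)-1)\,dk.\]
The harmonic function $\Theta_{|t|}[u_0]$ is $O(\log^{1/2}|t|)$ on $\Omega'$. So Lemma \ref{lem:osc} applies for large $|t|$, and
\[|h_t(z)|\leq\frac{C_\varphi|t|}{t^2+|z|^2}\,\|\tilde\sigma_t(z,\cdot)-1\|_{C^3(\Omega)}.\]
Lemma \ref{lem:flat} gives $\|h_t\|_2\to0$. Comparing with \eqref{eq:limit}, we conclude that
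\[\left|\int\varphi\,(s_*-\cT u_0)\,dk\right|\leq C\delta\|\varphi\|_\infty.\]
The set $U$ and the constant $C$ do not depend on $\delta$. Hence $s_*=\cT u_0$ on $U$. These sets cover almost all of $\Omega$, and $\Omega$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For part 1, approximate $\cT u_0$ in $\cH$ by $\varphi\in C_c^\infty(\Cp)$. By Lemma \ref{lem:osc} and a partition of unity, the function $\cF^{-1}(e^{i\Phi_t}\varphi)$ is $O(1/|t|)$ uniformly in $z$. Its $L^2$ norm on any disk of radius $r(t)$ therefore tends to zero. By Theorem \ref{thm:main}, its distance from $u(t)$ in $L^2$ tends to $\|\cT u_0-\varphi\|_{\cH}$, which is as small as we like.

For part 2, Theorem \ref{thm:main} shows that scattering in either direction is equivalent to the convergence of $e^{i\Theta_R[u_0]}\cT u_0$ in $\cH$, and that this limit is the scattering state. This is the stated condition. If $u_0\in L^p$ with $p<2$, the integral \eqref{eq:Theta} converges absolutely as $R\to\infty$. If $u_0$ is even, it vanishes.

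In part 3, condition \eqref{eq:weight} and the Cauchy--Schwarz inequality again give absolute convergence. Suppose that \eqref{eq:weight} fails. Let $O_n$ be the set of $v\in L^2_W$ for which there are $R'>R>n$ with
\[\left\|(e^{i\Theta_{R'}[v]}-e^{i\Theta_R[v]})\cT v\right\|_{\cH}>\|v\|_2.\]
This set is open by Theorem \ref{thm:plancherel}, and no element of $\bigcap_nO_n$ scatters. It remains to show that $O_n$ is dense.

Let $v\neq0$ be supported in $|z|<R$, with $R>n$. For $\tau\in\R$ and $R'>R$, put
\[\ell=\int_R^{R'}\frac{dr}{rW(r)},\qquad w=\frac\tau\ell\,\frac{x}{|z|^2W(|z|)}\,1_{R<|z|<R'}.\]
The square of the norm of $w$ in $L^2_W$ is $\pi\tau^2/\ell$, which tends to zero as $R'\to\infty$. A residue calculation gives
\[\int_0^{2\pi}\frac{\cos\vartheta\,d\vartheta}{\cos\vartheta+2k\sin\vartheta}=\frac{2\pi}{1-2ik}.\]
Hence $\Theta_{R'}[v+w]-\Theta_R[v+w]=\tau h(k)$, where $h=-2\re(1-2ik)^{-1}$ is negative on $\Cp$. The mean of $\|(e^{i\tau h}-1)\cT v\|_{\cH}^2$ over $\tau\in[0,T]$ tends to $2\|v\|_2^2$ as $T\to\infty$. So we can fix $\tau$ with $\|(e^{i\tau h}-1)\cT v\|_{\cH}>\|v\|_2$. By the continuity of $\cT$, we have $v+w\in O_n$ for all large $R'$.
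\end{proof}

\end{document}
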